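\documentclass[11pt,letterpaper]{article}

\usepackage{amssymb,amsmath,amsthm,enumitem}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}
\newtheorem{prp}{Proposition}[section]
\newtheorem{lmm}[prp]{Lemma}
\newtheorem{crl}[prp]{Corollary}

\theoremstyle{definition}
\newtheorem{dfn}[prp]{Definition}
\newtheorem{eg}[prp]{Example}

\theoremstyle{remark}
\newtheorem{rmk}[prp]{Remark}

\def\lra{\longrightarrow}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\cL{\mathcal L}
\def\supp{\textnormal{supp}}
\def\area{\textnormal{area}}
\def\length{\textnormal{length}}
\def\dist{\textnormal{dist}}
\def\jet{\textnormal{jet}}
\def\ver{\textnormal{ver}}
\def\mass{\mathbf M}
\def\dbar{\bar\partial}

\title{Holomorphic Curves with Short Boundary\\ and Symplectic Topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that a closed almost complex manifold, of any dimension, is tamed by a symplectic form if and only if the area of every compact pseudoholomorphic curve is bounded linearly by the integral of a fixed closed form and the length of the boundary. We also prove that every complex cycle is a limit of normalized connected immersed pseudoholomorphic curves whose boundaries have negligible length. Statements of this kind were known for surfaces that are only approximately holomorphic. Both results come from a duality: every linear isoperimetric inequality for pseudoholomorphic curves follows from Stokes' theorem, with the same constant.
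\end{abstract}

\tableofcontents

\section{Introduction}\label{intro_sec}

The theory of pseudoholomorphic curves \cite{Gr} starts from one estimate. If a symplectic form $\eta+d\beta$ tames the almost complex structure of a closed manifold, then Stokes' theorem bounds the area of a compact pseudoholomorphic curve by the integral of $\eta$ and the length of the boundary. Can this estimate hold for any other reason? Gromov \cite[Section~IV]{GrSp} suggested, and Cattalani \cite{Cat} proved, that a taming form exists if an area bound is assumed for all \textit{coarsely} holomorphic curves. These are closed surfaces whose tangent planes are nearly complex on average. They satisfy no equation, and the proof in \cite{Cat} depends on this freedom. In this paper, we answer the question for exact solutions of the Cauchy--Riemann equation.\\

Let $(X,J)$ be a connected smooth almost complex manifold without boundary. Fix a $J$-invariant Riemannian metric $g$ and let $\omega:=g(J\cdot,\cdot)$.

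\begin{dfn}\label{curve_dfn}
A \textit{bordered curve} in $X$ is a $J$-holomorphic immersion $u:\Sigma\lra X$ of a compact connected Riemann surface with smooth boundary. We write $[u]$ for its current of integration, and $\area(u)$ and $\length(\partial u)$ for the area of $\Sigma$ and the length of $\partial\Sigma$ in the metric $u^*g$.
\end{dfn}

No boundary condition is imposed, and the topology of $\Sigma$ is arbitrary.

\begin{thm}\label{tame_thm}
Let $(X,J)$ be a closed almost complex manifold and $\eta$ be a closed $2$-form on $X$. The class $[\eta]\in H^2(X,\R)$ contains a symplectic form taming $J$ if and only if there exist $C,K>0$ such that
\begin{equation}\label{area_eqn}
\area(u)\leq C\int_\Sigma u^*\eta+K\,\length(\partial u)
\end{equation}
for every bordered curve $u:\Sigma\lra X$.
\end{thm}

\begin{eg}\label{closed_eg}
Curves with boundary are needed in Theorem~\ref{tame_thm}. As noted in \cite{Cat}, Inoue surfaces \cite{Ino} have neither closed holomorphic curves nor symplectic forms. Closed curves are also insufficient when $J$ is tamed and generic. The product of three surfaces of genus two has a symplectic form in the class $-c_1$. In real dimension six, the expected dimension of the space of curves in a class $A$ is $2\langle c_1,A\rangle$ in every genus. Thus, a generic tamed $J$ on this product has no nonconstant closed curves.
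\end{eg}

Gromov's formulation concerns closed surfaces that are $\varepsilon$-close to being holomorphic outside a fraction $\delta$ of their area. The next corollary says that, for integral cycles, the first of these two errors can be taken to be zero.

\begin{crl}\label{cone_crl}
Let $(X,J)$ be a closed almost complex manifold. A class $h\in H^2(X,\R)$ contains a symplectic form taming $J$ if and only if there exist $\delta,C>0$ such that
$$\area(u)\leq C\langle h,[S]\rangle$$
for every integral $2$-cycle $S=[u]+R$, where $u$ is a bordered curve and $R$ has mass at most $\delta\,\area(u)$.
\end{crl}

By Sullivan \cite{Su}, the obstructions to taming are \textit{complex cycles}, that is, closed positive $2$-currents. The classical source of complex cycles, going back to Ahlfors, is a sequence of curves whose boundary length is negligible compared to their area. The next theorem shows that all complex cycles arise in this way. It also applies to currents with boundary. We denote the mass of a current by $\mass$.

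\begin{thm}\label{approx_thm}
Let $T\neq0$ be a compactly supported positive $2$-current on $(X,J)$ with $\mass(\partial T)<\infty$. There exist $c_i>0$ and bordered curves $u_i$, contained in a fixed compact set, such that $c_i[u_i]$ tends weakly to $T$ and
$$\lim_{i\to\infty}c_i\,\area(u_i)=\mass(T),\qquad \lim_{i\to\infty}c_i\,\length(\partial u_i)=\mass(\partial T).$$
In particular, if $T$ is a complex cycle, then $\length(\partial u_i)/\area(u_i)$ tends to zero.
\end{thm}

As $X$ need not be compact, the curves can be placed in any connected neighborhood of the support of $T$.

\begin{crl}\label{exist_crl}
For every $\varepsilon>0$, every closed almost complex manifold contains a bordered curve $u$ with $\length(\partial u)<\varepsilon\,\area(u)$.
\end{crl}

\begin{rmk}
Corollary~\ref{exist_crl} is false for disks. By Duval \cite{Du}, disks with negligible boundary exist only in the presence of an entire curve. Their limits, the Ahlfors currents, are studied in the symplectic setting in \cite{CatAhl}. Our construction gives no bound on the topology of the curves, and we do not claim that they are embedded.
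\end{rmk}

\begin{rmk}
For coarsely holomorphic curves, the analogues of Theorems~\ref{tame_thm} and~\ref{approx_thm} are \cite[Theorems~1 and~2]{Cat}. In dimension four, \cite{CatInt} deduces tameness from the existence of many closed curves, using positivity of intersections. Donaldson \cite{Don} constructs approximately holomorphic submanifolds when a symplectic form is given. In the integrable case, Demailly \cite{Dem} approximates closed positive currents of bidegree $(1,1)$ by divisors on projective and Stein manifolds, under a cohomological condition. His method uses potentials, so it yields curves only in complex surfaces. Approximation by closed subvarieties can fail when the dimension and the codimension both exceed one \cite{BH,AB}. The results above require no integrability, no symplectic form, and no restriction on the dimension.
\end{rmk}

Theorem~\ref{tame_thm} is a special case of the following duality, in which the form $\alpha$ need not be closed.

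\begin{thm}\label{dual_thm}
Let $\alpha$ be a smooth $2$-form on $(X,J)$ and $K\geq0$. The following are equivalent.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item Every bordered curve $u:\Sigma\lra X$ satisfies $\int_\Sigma u^*\alpha+K\,\length(\partial u)\geq0$.
\item For every compact $Y\subset X$ and $\varepsilon>0$, there is a smooth $1$-form $\beta$ on $X$ such that
\begin{equation}\label{primitive_eqn}
|\beta(v)|\leq(K+\varepsilon)|v|\quad\textnormal{and}\quad(\alpha+d\beta)(v,Jv)\geq-\varepsilon|v|^2\qquad\forall\,v\in TX|_Y.
\end{equation}
\end{enumerate}
\end{thm}

The curves are built from many small holomorphic squares, distributed according to a density on the space of $5$-jets of holomorphic disks. If the density is almost invariant under translation, then most sides can be paired so that adjacent squares agree to high order. After a tiny hole is cut at each vertex, the resulting surface can be made exactly holomorphic. Dually, the obstructions to finding such densities are functions on the jet space which are holomorphic in the highest derivative. Boundary length involves only the first derivative, so these functions are bounded in the higher ones. Liouville's theorem then removes the higher derivatives one at a time and leaves a bounded $1$-form. A further use of Liouville's theorem shows that this form can be smoothed.

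The use of the Hahn--Banach Theorem follows Federer \cite{Fe} and Sullivan \cite{Su}. Assembling a surface from a balanced measure on pieces is an idea familiar from Burago--Ivanov \cite{BI} and Kahn--Markovic \cite{KM}. The smoothing step is a commutator estimate of the type introduced in \cite{DL,Am}.\\

Section~\ref{prelim_sec} sets up the jet spaces. Section~\ref{main_sec} derives the results above from Propositions~\ref{realize_prp} and~\ref{primitive_prp}. The first of these is proved in Section~\ref{approx_sec} and the second in Section~\ref{primitive_sec}.

\section{Preliminaries}\label{prelim_sec}

A compactly supported $2$-current $T$ on $X$ is \textit{positive} if $T(\alpha)\geq0$ whenever $\alpha(v,Jv)\geq0$ for all $v\in TX$. Such a current is an integral of bivectors $v\wedge Jv$ against a finite measure on the unit tangent bundle over $\supp(T)$; see \cite{Su}. By Wirtinger's Inequality, $\mass(T)=T(\omega)$. In particular, $\area(u)=[u](\omega)$ for every bordered curve $u$.\\

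Fix a connection $\nabla$ on $TX$ with $\nabla J=0$. Let $Z_0:=X$ and
$$Z_l:=\big\{(x,p_1,\dots,p_l):x\in X,\ p_1,\dots,p_l\in T_xX,\ p_1\neq0\big\}\qquad\textnormal{for } l\geq1.$$
We write $z=s+it$ for the coordinate on $\C$ and set $e_1:=1$ and $e_2:=i$. A $J$-holomorphic immersion $u$ of a domain in $\C$ lifts to a map $\jet_l\,u$ into $Z_l$, given by $p_1=\partial_su$ and $p_{k+1}=\nabla_sp_k$. There are smooth maps $B_k:Z_k\lra TX$ over $X$, independent of $u$, such that
\begin{equation}\label{tder_eqn}
\partial_tu=Jp_1\quad\textnormal{and}\quad\nabla_tp_k=Jp_{k+1}+B_k(\jet_k\,u).
\end{equation}
Indeed, $B_1=\textnormal{Tor}(Jp_1,p_1)$, and commuting $\nabla_t$ with $\nabla_s$ gives $B_{k+1}=\nabla_sB_k+R^\nabla(Jp_1,p_1)p_k$, which depends only on the $(k+1)$-jet.

Using $\nabla$, we write a tangent vector to $Z_l$ as an $(l+1)$-tuple of vectors in $T_xX$. Define vector fields on $Z_l$ by
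$$V_1:=(p_1,p_2,\dots,p_l,0),\qquad V_2:=(Jp_1,\,Jp_2+B_1,\,\dots,\,Jp_l+B_{l-1},\,B_l).$$
For $q\in T_xX$, let $q^\ver:=(0,\dots,0,q)$. We call such vectors \textit{vertical}. By (\ref{tder_eqn}),
\begin{equation}\label{total_eqn}
\partial_s(\jet_l\,u)=V_1+p_{l+1}^\ver\quad\textnormal{and}\quad\partial_t(\jet_l\,u)=V_2+(Jp_{l+1})^\ver.
\end{equation}
It follows that, in a chart of $X$, each partial derivative of $u$ of order $l$ is a smooth function of $\jet_l\,u$.

\begin{lmm}[{cf.~\cite[Proposition~1.1]{IR}}]\label{disk_lmm}
For every compact $A\subset Z_5$, there exist $r_0>0$ and $J$-holomorphic immersions
$$u_j:\{|z|\leq r_0\}\lra X,\qquad j\in A,$$
such that $\jet_5\,u_j(0)=j$. They lie in a fixed compact set and are uniformly bounded in $C^6$.
\end{lmm}

This is the standard local existence theorem. After a dilation of a chart, $J$ is $C^\infty$-close to a constant structure. For a constant structure, the linear map sending $u$ to $\dbar u$ and the derivatives $\partial_s^ku(0)$, $k\leq5$, has a bounded right inverse in H\"older spaces. The lemma thus follows from the Implicit Function Theorem and the compactness of $A$. We do not need $u_j$ to depend continuously on $j$.

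Below, maps into $X$ are compared by means of a fixed embedding of $X$ in a Euclidean space, and $Z_5$ carries a fixed Riemannian metric.

\begin{lmm}\label{compare_lmm}
Let $A$ and $u_j$ be as in Lemma~\ref{disk_lmm} and $C_0>0$. There exists $C_1>0$ such that the following holds for all small $r>0$ and $a\in\{1,2\}$. Let $c:[0,r]\lra A$ be a smooth path with speed at most $C_0$ such that $c'-V_a(c)$ is vertical. Let $j=c(0)$, and let $j'\in A$ be within $r^6$ of $c(r)$. Then,
\begin{equation}\label{match_eqn}
\big\|u_j\big(r(\cdot+e_a)\big)-u_{j'}(r\,\cdot)\big\|_{C^2(\{|z|\leq2\})}\leq C_1r^6.
\end{equation}
\end{lmm}

\begin{proof}
By (\ref{total_eqn}), the path $\tilde c(\sigma):=\jet_5\,u_j(\sigma e_a)$ also has bounded speed, and $\tilde c'-V_a(\tilde c)$ is vertical. Work in a chart, and let $D_l$ be the largest distance between the projections of $c(\sigma)$ and $\tilde c(\sigma)$ to $Z_l$ for $\sigma\in[0,r]$. The paths start at the same point, so $D_5=O(r)$. For $l\leq4$, the velocities of their projections to $Z_l$ are given by the same smooth function on $Z_{l+1}$. Thus, $D_l=O(rD_{l+1})$, and so $D_l=O(r^{6-l})$.

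Therefore, the derivatives of order $l\leq5$ of $u_j(\cdot+re_a)$ and $u_{j'}$ at $0$ differ by $O(r^{6-l})$. Rescaling the variable by $r$ makes all of these differences $O(r^6)$. The sixth derivatives of the rescaled maps are also $O(r^6)$. The claim follows from Taylor's formula.
\end{proof}

\begin{dfn}\label{density_dfn}
A \textit{jet density} is a pair $(m,q)$, where $m\geq0$ is a smooth compactly supported density on $Z_5$ and $q:Z_5\lra TX$ is a smooth map over $X$ with compact support in $\{m>0\}$. It determines vector fields
$$W_1:=V_1+q^\ver\quad\textnormal{and}\quad W_2:=V_2+(Jq)^\ver.$$
Its \textit{current} and its \textit{boundary length} are
$$T_m(\alpha):=\int_{Z_5}\alpha(p_1,Jp_1)\,m\quad\textnormal{and}\quad
\ell(m,q):=\int_{Z_5}|p_1|\big(|\cL_{W_1}m|+|\cL_{W_2}m|\big),$$
where $\cL$ is the Lie derivative.
\end{dfn}

The pairs $(m,qm)$ coming from jet densities form a convex cone. The current $T_m$ and the densities $\cL_{W_a}m$ depend linearly on $(m,qm)$. Thus, $\ell$ is subadditive and positively homogeneous on this cone.

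\section{Proofs of the Main Results}\label{main_sec}

The next two propositions connect jet densities to curves and to $1$-forms, respectively.

\begin{prp}\label{realize_prp}
For every jet density $(m,q)$ with $m\neq0$, there exist $c_i>0$ and bordered curves $u_i$, contained in a fixed compact set, such that $c_i[u_i]$ tends weakly to $T_m$ and
$$\limsup_{i\to\infty}c_i\,\length(\partial u_i)\leq\ell(m,q).$$
\end{prp}

\begin{prp}\label{primitive_prp}
Let $\alpha$ be a smooth $2$-form on $X$ and $K\geq0$. If
\begin{equation}\label{jetineq_eqn}
T_m(\alpha)+K\ell(m,q)\geq0
\end{equation}
for every jet density $(m,q)$, then statement \textnormal{(b)} of Theorem~\ref{dual_thm} holds.
\end{prp}

\begin{proof}[{\bf{\emph{Proof of Theorem \ref{dual_thm}}}}]
If (a) holds, then Proposition~\ref{realize_prp} gives (\ref{jetineq_eqn}), and Proposition~\ref{primitive_prp} gives (b). If (b) holds, we apply it with $Y=u(\Sigma)$. By Stokes' theorem,
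$$\int_\Sigma u^*\alpha+(K+\varepsilon)\,\length(\partial u)\geq\int_\Sigma u^*(\alpha+d\beta)\geq-\varepsilon\,\area(u).$$
Letting $\varepsilon$ tend to zero gives (a).
\end{proof}

\begin{proof}[{\bf{\emph{Proof of Theorem \ref{tame_thm}}}}]
Suppose $\eta+d\beta$ tames $J$. As $X$ is compact, $|v|^2\leq C(\eta+d\beta)(v,Jv)$ for some $C>0$ and all $v$. Stokes' theorem then gives (\ref{area_eqn}).

Conversely, (\ref{area_eqn}) is statement (a) of Theorem~\ref{dual_thm} for $\alpha=C\eta-\omega$. Taking $Y=X$ and $\varepsilon=1/2$ in (b) yields $\beta$ with $(C\eta+d\beta)(v,Jv)\geq|v|^2/2$. The closed form $\eta+d\beta/C$ thus tames $J$. In particular, it is nondegenerate.
\end{proof}

\begin{proof}[{\bf{\emph{Proof of Corollary \ref{exist_crl}}}}]
A closed manifold has no exact symplectic form. By Theorem~\ref{tame_thm}, (\ref{area_eqn}) with $\eta=0$ therefore fails for every $K$.
\end{proof}

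\begin{proof}[{\bf{\emph{Proof of Theorem \ref{approx_thm}}}}]
Let $U$ be a connected precompact open neighborhood of $\supp(T)$. Let $\mathcal C$ be the set of pairs $(T_m,\lambda)$, where $(m,q)$ is a jet density over $U$ and $\lambda\geq\ell(m,q)$. It is a convex cone in the product of the space of compactly supported $2$-currents on $X$ with $\R$.

Suppose $(T,\mass(\partial T))$ is not in the weak closure of $\mathcal C$. By the Hahn--Banach Theorem, there are a smooth $2$-form $\alpha$ on $X$ and $K\in\R$ such that
$$T_m(\alpha)+K\lambda\geq0\quad\forall\,(T_m,\lambda)\in\mathcal C\qquad\textnormal{and}\qquad T(\alpha)+K\mass(\partial T)<0.$$
As $\lambda$ can be increased, $K\geq0$. Apply Proposition~\ref{primitive_prp} to the manifold $U$, with $Y=\supp(T)$. The resulting form $\beta$ gives
$$T(\alpha)=T(\alpha+d\beta)-\partial T(\beta)\geq-\varepsilon\mass(T)-(K+\varepsilon)\mass(\partial T).$$
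For small $\varepsilon$, this is a contradiction.

Choose a sequence of smooth $2$-forms which contains $\omega$ and is dense in the uniform norm on $\overline U$. By the above, Proposition~\ref{realize_prp} applied to $U$, and a diagonal argument, there are $c_i>0$ and bordered curves $u_i$ in $U$ such that $c_i[u_i]$ tends to $T$ on each of these forms and
$$\limsup_{i\to\infty}c_i\,\length(\partial u_i)\leq\mass(\partial T).$$
Evaluation on $\omega$ shows that $c_i\,\area(u_i)$ tends to $\mass(T)$. The masses are thus bounded, so $c_i[u_i]$ tends weakly to $T$. Finally, $\mass(\partial T)\leq\liminf c_i\,\length(\partial u_i)$, because mass is weakly lower semicontinuous.
\end{proof}

\begin{proof}[{\bf{\emph{Proof of Corollary \ref{cone_crl}}}}]
If $\eta\in h$ tames $J$, then $[u](\eta)\geq c\,\area(u)$ and $|R(\eta)|\leq c'\mass(R)$ for some $c,c'>0$. This gives the stated bound with $\delta=c/2c'$ and $C=2/c$.

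Suppose $h$ contains no taming form. Separating the affine space $h$ from the open cone of forms that are positive on complex lines yields a complex cycle $T\neq0$ with $\langle h,[T]\rangle\leq0$, as in \cite{Su}. Take $c_i$ and $u_i$ as in Theorem~\ref{approx_thm}. In a closed manifold, a null-homologous integral $1$-cycle bounds an integral current whose mass is at most a fixed multiple of its own. This follows from the Deformation Theorem \cite{FF}, applied to a triangulation, by filling a basis of the group of simplicial boundaries. Thus, there are integral cycles $S_i=[u_i]+R_i$ such that $c_i\mass(R_i)$ tends to zero. Then $\mass(R_i)/\area(u_i)$ tends to zero, while
$$\lim_{i\to\infty}\frac{\langle h,[S_i]\rangle}{\area(u_i)}=\frac{\langle h,[T]\rangle}{\mass(T)}\leq0.$$
Hence, the stated bound fails for all $\delta$ and $C$.
\end{proof}

\section{Approximation of Jet Densities}\label{approx_sec}

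We now prove Proposition~\ref{realize_prp}. Lemmas~\ref{linear_lmm} and~\ref{glue_lmm} turn a collection of well-matched holomorphic squares into a curve. It is essential that their estimates depend neither on the number of squares nor on the way they are glued. The squares are then obtained by sampling a jet density.\\

Fix a compact set $A\subset Z_5$, disks $u_j$ as in Lemma~\ref{disk_lmm}, and $C_1>0$. The constants in the next two lemmas depend only on these data.

\begin{dfn}\label{tiling_dfn}
An \textit{$r$-tiling} consists of finitely many copies $Q_\nu$ of the square $[0,1]^2\subset\C$, a label $j_\nu\in A$ for each of them, and gluings by translation of some right sides to left sides and of some top sides to bottom sides. Each side is glued at most once. If $Q_{\nu'}$ is glued to $Q_\nu$ in the direction $e_a$, we require (\ref{match_eqn}) to hold for $j=j_\nu$ and $j'=j_{\nu'}$. A side which is not glued is \textit{free}.
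\end{dfn}

Given an $r$-tiling, let $v_\nu(z):=u_{j_\nu}(rz)$. Let $S$ be the surface obtained by performing the gluings and deleting all vertices and all free sides. It is a flat Riemann surface with a local isometry to the punctured torus $(\C/\Z[i])-\{0\}$.

For $z\in S\cap Q_\nu$, let $\delta(z)$ be the distance from $z$ to the union of the vertices and free sides of $Q_\nu$. On a glued side, this is the distance to the nearer endpoint. Thus, $\delta$ is a well-defined $1$-Lipschitz function on $S$. The Euclidean disk of radius $2\delta(z)/3$ about $z$ embeds in $S$. Set
$$\rho:=r^2\quad\textnormal{and}\quad L:=(\log\rho)^2.$$
For a point $z$ with $\delta(z)\geq3\rho$ and a function $F$ defined near it, let $|F|_z$ be the $C^{0,1/2}$-norm of $w\mapsto F(z+\rho w)$ on the unit disk. Realize $(TX,J)$ as a complex subbundle of a trivial bundle $X\times\C^M$. Let $\mathcal E$ be the Banach space of maps $e:S\lra\C^M$ which vanish on $\{\delta\leq4\rho\}$ and have finite norm
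$$\|e\|:=\sup_{\delta(z)\geq3\rho}\delta(z)\,|e|_z.$$

\begin{lmm}\label{linear_lmm}
There is a linear map assigning to each $e\in\mathcal E$ a map $\zeta_e:\{\delta>\rho\}\lra\C^M$ such that $\partial_{\bar z}\zeta_e=e$ and
\begin{equation}\label{linear_eqn}
|\zeta_e|_z+\rho\,|d\zeta_e|_z\leq\frac{CL\|e\|}{\delta(z)}\qquad\textnormal{whenever }\delta(z)\geq3\rho.
\end{equation}
\end{lmm}

\begin{proof}
Each component of $\{\delta>\rho\}$ is precompact in $S$ and has nonempty piecewise smooth boundary. Let $\varphi$ solve $\Delta\varphi=4e$ on this set with zero boundary values, and let $\zeta_e:=\partial_z\varphi$.

We bound $\varphi$ with a barrier pulled back from the torus. Let
$$k(s):=\frac1{\max\big(\dist(s,\Z),\rho\big)}\quad\textnormal{and}\quad\bar k:=\int_0^1k(s)\,ds\leq C|\log\rho|.$$
As $\delta\geq\min(\dist(s,\Z),\dist(t,\Z))$, we have $1/\delta\leq k(s)+k(t)$ on $\{\delta>\rho\}$. Let $y$ be the periodic solution of $-y''=k-\bar k$ with mean zero, so that $|y|\leq C\bar k$. Let $\Gamma$ be a Green's function of the torus, normalized so that $-\Delta\Gamma=1$ away from $0$. Its singularity is logarithmic, so $|\Gamma|\leq C|\log\rho|$ on $\{\delta\geq\rho\}$. The function $\psi:=y(s)+y(t)+2\bar k\Gamma$ therefore satisfies
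$$-\Delta\psi=k(s)+k(t)\geq1/\delta\quad\textnormal{and}\quad|\psi|\leq CL.$$
Since $|e|\leq\|e\|/\delta$, the maximum principle gives $|\varphi|\leq CL\|e\|$.

Let $\delta(z)\geq3\rho$. The open disk of radius $2\delta(z)/3$ about $z$ lies in $\{\delta>\rho\}$, and $|e|\leq3\|e\|/\delta(z)$ on it. The interior gradient estimate \cite[Theorem~3.9]{GT} gives $|\zeta_e|\leq CL\|e\|/\delta(z)$ on the disk of radius $\delta(z)/2\geq3\rho/2$. The interior Schauder estimate for $\partial_{\bar z}\zeta_e=e$, from the disk of radius $3\rho/2$ to the disk of radius $\rho$, now gives (\ref{linear_eqn}).
\end{proof}

\begin{lmm}\label{glue_lmm}
For all small $r$ and every $r$-tiling, there is a $J$-holomorphic immersion $u:\{\delta>5\rho\}\lra X$ such that
\begin{equation}\label{glue_eqn}
\|u-v_\nu\|_{C^1(Q_\nu\cap\{\delta>5\rho\})}\leq CLr^2\qquad\forall\,\nu.
\end{equation}
\end{lmm}

\begin{proof}
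We first interpolate across the glued sides. Let $\theta:\R\lra[0,1]$ be a smooth function equal to $0$ on $(-\infty,-1/2]$ and to $1$ on $[1/2,\infty)$. Suppose $Q_{\nu'}$ is glued to the right of $Q_\nu$. In the coordinates of $Q_{\nu'}$, let $v:=v_\nu(\cdot+1)$ and define
$$f:=\exp_v\Big(\theta\Big(\frac{s}{t(1-t)}\Big)\exp_v^{-1}v_{\nu'}\Big)\qquad\textnormal{on}\quad\big\{0<t<1,\ |s|\leq t(1-t)/2\big\}.$$
Do the same along the horizontal glued sides. These regions are disjoint. On the rest of $S\cap Q_\nu$, let $f:=v_\nu$. This defines a smooth map $f:S\lra X$. The derivatives of order $k$ of the cutoff functions are $O(\delta^{-k})$. By (\ref{match_eqn}), the derivatives of order $k\leq2$ of $f-v_\nu$ on $Q_\nu$ are thus $O(r^6\delta^{-k})$.

Let $\dbar_Jf:=\frac12(\partial_sf+J\partial_tf)$, viewed as a map to $\C^M$. The maps $v_\nu$ are $J$-holomorphic, and their first and second derivatives are $O(r)$. Therefore,
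\begin{equation}\label{error_eqn}
|df|_z\leq Cr\quad\textnormal{and}\quad|\dbar_Jf|_z\leq\frac{Cr^6}{\delta(z)}\qquad\textnormal{whenever }\delta(z)\geq3\rho.
\end{equation}

Let $\Pi_x:\C^M\lra T_xX$ be the orthogonal projection. It is complex linear. We look for $u$ in the form $u=\exp_f(\Pi_f\zeta)$ with $\zeta$ a small map to $\C^M$. Consider the equation
\begin{equation}\label{system_eqn}
\Pi_f\big(\dbar_Ju\big)+(1-\Pi_f)\,\partial_{\bar z}\zeta=0.
\end{equation}
The two summands are orthogonal, and $\Pi_f$ is injective on $T_uX$ when $\zeta$ is small. Thus, (\ref{system_eqn}) implies $\dbar_Ju=0$. By the chain rule, its left-hand side is linear in $(df,d\zeta)$, with coefficients that are smooth functions of $(f,\zeta)$. Evaluating these coefficients at $\zeta=0$ shows that (\ref{system_eqn}) has the form
$$\partial_{\bar z}\zeta+\dbar_Jf+P(f,\zeta)\,df+P'(f,\zeta)\,d\zeta=0,$$
where $P$ and $P'$ are smooth and vanish at $\zeta=0$.

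Let $\chi$ be the continuous function equal to $0$ on $\{\delta\leq4\rho\}$, to $1$ on $\{\delta\geq5\rho\}$, and to $\delta/\rho-4$ in between. The norms $|\chi|_z$ are uniformly bounded. Define
$$\mathcal F(e):=-\chi\big(\dbar_Jf+P(f,\zeta_e)\,df+P'(f,\zeta_e)\,d\zeta_e\big)\in\mathcal E.$$
By (\ref{error_eqn}), $\|\mathcal F(0)\|\leq C_2r^6$ for some $C_2$. If $\|e\|\leq2C_2r^6$, then (\ref{linear_eqn}) gives
\begin{equation}\label{zeta_eqn}
|\zeta_e|_z\leq CLr^4\quad\textnormal{and}\quad|d\zeta_e|_z\leq CLr^2.
\end{equation}
For $e$ and $e'$ in this ball, (\ref{error_eqn}) and (\ref{zeta_eqn}) give
$$\big|\mathcal F(e)-\mathcal F(e')\big|_z\leq C(r+Lr^2)\,|\zeta_{e-e'}|_z+CLr^4\,|d\zeta_{e-e'}|_z.$$
By (\ref{linear_eqn}), it follows that
$$\|\mathcal F(e)-\mathcal F(e')\|\leq C(Lr+L^2r^2)\,\|e-e'\|.$$
For small $r$, the map $\mathcal F$ is thus a contraction of this ball. If $e$ is its fixed point, then $\zeta_e$ solves (\ref{system_eqn}) on $\{\delta>5\rho\}$. The corresponding map $u$ is $J$-holomorphic there, and so it is smooth. The bound (\ref{glue_eqn}) follows from (\ref{zeta_eqn}) and the bounds on $f-v_\nu$. Finally, writing $p_1$ for the first-order component of $j_\nu$,
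\begin{equation}\label{du_eqn}
du=r\,(p_1\,ds+Jp_1\,dt)+O(Lr^2)\qquad\textnormal{on }Q_\nu\cap\{\delta>5\rho\}.
\end{equation}
As $|p_1|$ is bounded below on $A$, the map $u$ is an immersion.
\end{proof}

We restrict $u$ to the compact surface $\Sigma$ obtained from $\{\delta\geq6\rho\}$ by slightly smoothing the boundary. Up to this smoothing, $\Sigma\cap Q_\nu$ is obtained from $Q_\nu$ by removing quarter-disks of radius $6\rho$ at the vertices and strips of width $6\rho$ along the free sides. In particular, $\Sigma$ is connected if $S$ is. By (\ref{du_eqn}), for every smooth $2$-form $\alpha$,
\begin{align}
\int_\Sigma u^*\alpha&=r^2\sum_\nu\big(\alpha(p_1,Jp_1)(j_\nu)+o(1)\big),\label{tilearea_eqn}\\
\length(\partial u)&\leq r\sum_\nu n_\nu\big(|p_1|(j_\nu)+o(1)\big)+\sum_\nu O(r^3),\label{tilelength_eqn}
\end{align}
where $n_\nu$ is the number of free sides of $Q_\nu$. The errors are uniform over all $r$-tilings as $r$ tends to zero. The last sum accounts for the holes at the vertices.

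\begin{proof}[{\bf{\emph{Proof of Proposition \ref{realize_prp}}}}]
By scaling, we may assume that $m$ has total mass $1$. We first choose $A$ and $C_1$. An immersed path $\gamma:[0,1]\lra X$ lifts to the path
$$\hat\gamma:=(\gamma,\gamma',\nabla\gamma',\dots,\nabla^4\gamma')$$
in $Z_5$, and $\hat\gamma'-V_1(\hat\gamma)$ is vertical. As $X$ is connected and has dimension at least two, any two points of $Z_5$ are joined by such a lift. Nearby pairs of points are joined by $C^6$-close paths. By compactness, any two points of $\supp(m)$ are joined by a lift which lies in a fixed compact set $A$ and has speed at most a fixed $C_0$. Enlarge $A$ to contain a neighborhood of $\supp(m)$, and enlarge $C_0$ to bound $W_1$ and $W_2$ on $A$. Take $C_1$ from Lemma~\ref{compare_lmm}. Let $r$ be the reciprocal of a large integer.\\

\noindent\textit{Step 1: matching the sides.} Let $\phi_a$ be the time $r$ flow of $W_a$, which is defined near $\supp(m)$. As $m$ is smooth,
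\begin{equation}\label{flow_eqn}
\phi_{a*}m-m=-r\,\cL_{W_a}m+O(r^2).
\end{equation}
Partition $A$ into finitely many Borel sets $A_k$ of diameter at most $r^6$. Choose $j_1,j_2,\ldots\in\supp(m)$ independently with distribution $m$. By the law of large numbers, we may assume that the empirical measure of $j_1,\dots,j_N$ converges to $m$, both weakly and on each of the sets $A_k$ and $\phi_a^{-1}(A_k)$.

Take $N$ squares with labels $j_1,\dots,j_N$. For each $a$ and $k$, pair as many as possible of the indices $\nu$ with $\phi_a(j_\nu)\in A_k$ with indices $\nu'$ with $j_{\nu'}\in A_k$. For each pair, glue $Q_{\nu'}$ to $Q_\nu$ in the direction $e_a$. By Lemma~\ref{compare_lmm}, applied to the flow lines of $W_a$, the result is an $r$-tiling.

The number of sides left over for given $a$ and $k$, divided by $N$, tends to $|(\phi_{a*}m-m)(A_k)|$. The labels of the corresponding squares are within $O(r)$ of $A_k$. By (\ref{flow_eqn}), we can thus choose $N=N(r)$ so large that
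\begin{equation}\label{free_eqn}
\frac1N\sum_\nu n_\nu=O(r)\quad\textnormal{and}\quad\frac1N\sum_\nu n_\nu\,|p_1|(j_\nu)\leq r\,\ell(m,q)+O(r^2),
\end{equation}
and so that the empirical measure of the labels tends weakly to $m$ as $r$ tends to zero.\\

\noindent\textit{Step 2: making the tiling connected.} Consider the graph whose vertices are the squares and whose edges are the gluings. A component which is a tree has more free sides than squares. By (\ref{free_eqn}), such components contain $O(r)N$ squares in total. We discard them.

Each remaining component has a nonseparating edge. Cut $N'$ copies of the component along this edge and reglue them cyclically, omitting one of the $N'$ gluings. The result is connected. To each of the two sides exposed by the omission, attach a new square with the label of the square that would have been glued there. One of these two new squares has a free right side, and the other has a free left side.

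Order the components. Join the former square of each component to the latter square of the next component by a horizontal row of squares with labels
$$\hat\gamma(r),\ \hat\gamma(2r),\ \dots,\ \hat\gamma(1-r),$$
where $\hat\gamma$ is one of the lifts chosen above between the two labels. By Lemma~\ref{compare_lmm}, we obtain a connected $r$-tiling. The number of added squares does not depend on $N'$. For $N'$ large, this tiling therefore satisfies (\ref{free_eqn}), with $N$ now denoting its number of squares, and its labels still equidistribute according to $m$.\\

\noindent\textit{Step 3: conclusion.} Lemma~\ref{glue_lmm} yields a bordered curve $u_r$. Let $c_r:=1/(Nr^2)$. By (\ref{tilearea_eqn}), $c_r[u_r]$ tends weakly to $T_m$. By (\ref{tilelength_eqn}) and (\ref{free_eqn}),
$$c_r\,\length(\partial u_r)\leq\ell(m,q)+o(1).\qedhere$$
\end{proof}

\section{Construction of Primitives}\label{primitive_sec}

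It remains to prove Proposition~\ref{primitive_prp}. Lemma~\ref{descent_lmm} produces a bounded measurable form $\beta$, and Lemma~\ref{smooth_lmm} smooths it. For a bounded measurable $1$-form $\beta$, we write $\alpha+d\beta\geq0$ if $(\alpha+d\beta)(v,Jv)$ is a nonnegative distribution for every constant vector field $v$ in every chart.

\begin{lmm}\label{descent_lmm}
If (\ref{jetineq_eqn}) holds for every jet density, then there is a measurable $1$-form $\beta$ on $X$ such that $|\beta|\leq K$ and $\alpha+d\beta\geq0$.
\end{lmm}

\begin{proof}
Let $\mathcal B$ be the Banach space of pairs $w=(w_1,w_2)$ of measurable densities on $Z_5$ with finite norm $\|w\|:=\int|p_1|(|w_1|+|w_2|)$. Define
$$\mathcal P(w):=\inf_{(m,q)}\Big(T_m(\alpha)+K\big\|w-(\cL_{W_1}m,\cL_{W_2}m)\big\|\Big).$$
Taking $m=0$ gives $\mathcal P(w)\leq K\|w\|$, and (\ref{jetineq_eqn}) gives $\mathcal P(w)\geq-K\|w\|$. The function $\mathcal P$ is sublinear. By the Hahn--Banach Theorem, there is a linear functional on $\mathcal B$ bounded above by $\mathcal P$. It is given by a pair of measurable functions $\Phi_1,\Phi_2$ on $Z_5$ such that
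\begin{equation}\label{Phibound_eqn}
|\Phi_1|,\,|\Phi_2|\leq K|p_1|.
\end{equation}
Its value on $(\cL_{W_1}m,\cL_{W_2}m)$ is at most $T_m(\alpha)$. In terms of distributions, this says that
\begin{equation}\label{weak_eqn}
\big\langle\alpha(p_1,Jp_1)+V_1\Phi_1+V_2\Phi_2+q^\ver\Phi_1+(Jq)^\ver\Phi_2,\ m\big\rangle\geq0
\end{equation}
for every jet density $(m,q)$.

We say that a pair of functions on $Z_l$ satisfies $(*_l)$ if it satisfies (\ref{Phibound_eqn}) and
\begin{equation}\label{star_eqn}
\alpha(p_1,Jp_1)+V_1\Phi_1+V_2\Phi_2\geq0,\qquad q^\ver\Phi_1+(Jq)^\ver\Phi_2=0\quad\forall\,q,
\end{equation}
in the sense of distributions on $Z_l$. In (\ref{weak_eqn}), $q$ can be multiplied by any real number. Thus, our pair satisfies $(*_5)$.

Suppose a pair satisfies $(*_l)$, and let $\Psi:=\Phi_1-i\Phi_2$. The equation in (\ref{star_eqn}), applied to $q$ and to $Jq$, gives $(Jq)^\ver\Psi=i\,q^\ver\Psi$. By Fubini's theorem and Weyl's lemma, $\Psi$ is a holomorphic function of $p_l$ on almost every fiber of $Z_l\lra Z_{l-1}$.

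If $l\geq2$, then $\Psi$ is bounded on such a fiber by (\ref{Phibound_eqn}). By Liouville's theorem, $\Phi_1$ and $\Phi_2$ are pulled back from $Z_{l-1}$. The vector fields $V_1$ and $V_2$ on $Z_l$ project to $V_1+p_l^\ver$ and $V_2+(Jp_l)^\ver$ on $Z_{l-1}$. The inequality in (\ref{star_eqn}) thus becomes
$$\alpha(p_1,Jp_1)+V_1\Phi_1+V_2\Phi_2+p_l^\ver\Phi_1+(Jp_l)^\ver\Phi_2\geq0,$$
where all derivatives are now taken on $Z_{l-1}$. The left-hand side is affine in $p_l$, which ranges over a vector space. Therefore, its linear part vanishes and its constant part is nonnegative. This is $(*_{l-1})$.

After four such steps, we obtain a pair on $Z_1$ satisfying $(*_1)$. For almost every $x$, the function $\Psi$ is holomorphic on $T_xX-\{0\}$ and bounded by $2K|p_1|$. It therefore extends over the origin and is complex linear. Thus, $\beta:=\textnormal{Im}\,\Psi$ is a measurable $1$-form with
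$$\Phi_1=\beta(Jp_1),\qquad\Phi_2=-\beta(p_1),\qquad|\beta|\leq K.$$
For functions of this form, $V_1\Phi_1+V_2\Phi_2=d\beta(p_1,Jp_1)$. If $\beta$ is smooth, this is the identity
$$\partial_s\big(\beta(\partial_tu)\big)-\partial_t\big(\beta(\partial_su)\big)=d\beta(\partial_su,\partial_tu)$$
at the center of a holomorphic disk with $2$-jet $(x,p_1,0)$. The general case follows by approximation in $L^1_{\textnormal{loc}}$. Hence, $(\alpha+d\beta)(p_1,Jp_1)$ is a nonnegative distribution on $Z_1$. In a chart, it is a polynomial in $p_1$ whose coefficients are distributions on $X$. It is thus nonnegative for each fixed $p_1$.
\end{proof}

Smoothing $\beta$ requires care. Averaging at scale $\tau$ changes $J$ by $O(\tau)$, while $d\beta$ has size $1/\tau$ at that scale. The resulting error is bounded, but it is not obviously small. The next lemma will show that it tends to zero wherever positivity could be lost.

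\begin{lmm}\label{liouville_lmm}
Let $b$ be a bounded measurable real $1$-form on $\C^n$ and $p$ be the first coordinate vector. If
$$db(p,iv)+db(v,ip)=0$$
for every constant vector field $v$, then $db(p,\cdot)=0$.
\end{lmm}

\begin{proof}
After convolution, we may assume that $b$ is smooth and that each of its derivatives is bounded. Write $b=\sum_k(b_k\,dz_k+\bar b_k\,d\bar z_k)$. The assumption says that $p$ lies in the kernel of the $(1,1)$-part of $db$, that is,
\begin{equation}\label{kernel_eqn}
\partial_{\bar z_1}b_k=\partial_{z_k}\bar b_1\qquad\forall\,k.
\end{equation}
It remains to show that the functions $F_k:=\partial_{z_1}b_k-\partial_{z_k}b_1$ vanish. By (\ref{kernel_eqn}),
$$\partial_{\bar z_1}F_k=\partial_{z_k}\big(\partial_{z_1}\bar b_1-\partial_{\bar z_1}b_1\big)=0.$$
As $F_k$ is bounded, it does not depend on $z_1$.

Average the translates of $b$ over larger and larger disks in the $z_1$-line. A subsequence of the averages converges in $C^\infty_{\textnormal{loc}}$ to a bounded form which does not depend on $z_1$, satisfies (\ref{kernel_eqn}), and has the same functions $F_k$. For this form, (\ref{kernel_eqn}) says that $b_1$ is holomorphic on $\C^n$. So $b_1$ is constant, and $F_k=-\partial_{z_k}b_1=0$.
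\end{proof}

\begin{lmm}\label{smooth_lmm}
Let $\beta$ be a measurable $1$-form on $X$ with $|\beta|\leq K$ and $\alpha+d\beta\geq0$. For every compact $Y\subset X$ and $\varepsilon>0$, there is a smooth $1$-form satisfying (\ref{primitive_eqn}).
\end{lmm}

\begin{proof}
It suffices to construct the form near $Y$. Let $2n$ be the dimension of $X$. Let $\kappa:[0,\infty)\lra[0,1]$ be a smooth function which equals $1$ near $0$ and is supported below the injectivity radius of $g$ on a neighborhood of $Y$. For $\tau>0$ and $w\in T_xX$, let
$$G_\tau(w):=c_\tau\tau^{-2n}\kappa(|w|)\,e^{-|w|^2/\tau^2},$$
where $c_\tau$ is chosen so that $G_\tau$ has integral $1$. For $v\in T_xX$, let $v^H$ be its horizontal lift to $TX$ with respect to the Levi-Civita connection. Define
$$\beta_\tau(v):=\int_{T_xX}(\exp^*\beta)(v^H)\,G_\tau(w)\,dw.$$
The substitution $y=\exp_xw$ shows that $\beta_\tau$ is smooth. In normal coordinates at $x$, the Jacobi equation gives
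\begin{equation}\label{jacobi_eqn}
d\exp(v^H)=v+O(|w|^2),
\end{equation}
with a smooth error term. In particular, $|\beta_\tau|\leq K+O(\tau^2)$.

We claim that, for unit vectors $v,v'\in T_xX$,
\begin{equation}\label{dbeta_eqn}
d\beta_\tau(v,v')=\big\langle d\beta(v,v'),G_\tau\big\rangle+O(K\tau).
\end{equation}
On the right-hand side, $v$ and $v'$ are constant vector fields in normal coordinates at $x$. By approximation, it suffices to prove this for smooth $\beta$. Extend $v$ and $v'$ to vector fields. Parallel transport preserves $G_\tau\,dw$, so
$$d\beta_\tau(v,v')=\int_{T_xX}\Big((\exp^*d\beta)(v^H,v'^H)+(\exp^*\beta)\big([v^H,v'^H]-[v,v']^H\big)\Big)G_\tau\,dw.$$
The difference of brackets is a curvature term of size $O(|w|)$ and contributes $O(K\tau)$. In the first term, we use (\ref{jacobi_eqn}) and integrate the error by parts. It is bounded by a multiple of $K\int(|w|^2|dG_\tau|+|w|G_\tau)\,dw=O(K\tau)$. This proves (\ref{dbeta_eqn}).\\

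We now show that $\beta_\tau$ satisfies (\ref{primitive_eqn}) for all small $\tau$. If not, there are $\tau_k$ tending to zero, points $x_k\in Y$, and unit vectors $v_k\in T_{x_k}X$ such that
\begin{equation}\label{contra_eqn}
(\alpha+d\beta_{\tau_k})(v_k,Jv_k)\leq-\varepsilon.
\end{equation}
Identify $T_{x_k}X$ unitarily with $\C^n$ so that $v_k$ becomes the first coordinate vector $p$. In the resulting normal coordinates, let $b_k$, $a_k$, and $J_k$ be the tensors whose coefficients at $w$ are those of $\beta$, $\alpha$, and $J$ at $\tau_kw$. They are defined on balls exhausting $\C^n$, and
\begin{equation}\label{scaled_eqn}
(\tau_ka_k+db_k)(v,J_kv)\geq0
\end{equation}
for every constant vector field $v$. Let
$$\xi_k:=\tau_k^{-1}(J_kp-ip)\quad\textnormal{and}\quad H_k(w):=\tau_k^{2n}G_{\tau_k}(\tau_kw).$$
The functions $H_k$ converge to a Gaussian $H$. After passing to a subsequence, $b_k$ converges weak-$*$ in $L^\infty$ to a bounded form $b$ on $\C^n$, and $\xi_k$ converges in $C^1_{\textnormal{loc}}$ to a real linear vector field $\xi$. Moreover, $|\xi_k|\leq C|w|$ and $|d\xi_k|\leq C$. Thus, $H_k$ and $H_k\xi_k$ converge in $W^{1,1}(\C^n)$, and integration by parts gives
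\begin{align*}
I_k&:=\big\langle db_k(p,ip),H_k\big\rangle\lra\big\langle db(p,ip),H\big\rangle,\\
E_k&:=\big\langle db_k(p,\xi_k),H_k\big\rangle\lra\big\langle db(p,\xi),H\big\rangle.
\end{align*}
By (\ref{dbeta_eqn}) and by (\ref{scaled_eqn}) with $v=p$,
\begin{equation}\label{chain_eqn}
(\alpha+d\beta_{\tau_k})(v_k,Jv_k)=\alpha(v_k,Jv_k)+\tau_k^{-1}I_k+o(1)\geq-E_k+o(1).
\end{equation}

By (\ref{contra_eqn}) and the equality in (\ref{chain_eqn}), $I_k\leq C\tau_k$. Hence, $\langle db(p,ip),H\rangle\leq0$. On the other hand, passing to the limit in (\ref{scaled_eqn}) shows that $db(v,iv)$ is a nonnegative measure for every constant $v$. As $H$ is positive everywhere, $db(p,ip)=0$ on all of $\C^n$. Applying the nonnegativity to $p+\lambda v$ for small $\lambda$ of either sign, we find that
$$db(p,iv)+db(v,ip)=0\qquad\forall\,v.$$
By Lemma~\ref{liouville_lmm}, $db(p,\xi)=0$. So $E_k$ tends to zero, and (\ref{chain_eqn}) contradicts (\ref{contra_eqn}).
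\end{proof}

\begin{proof}[{\bf{\emph{Proof of Proposition \ref{primitive_prp}}}}]
Apply Lemma~\ref{smooth_lmm} to the form provided by Lemma~\ref{descent_lmm}.
\end{proof}

\end{document}
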